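\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\sfr}{\mathfrak{s}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title[Return probability of the RWRC]{Sharp asymptotics for the return probability\\ of a random walk among random conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}{\small {\bf Abstract:} We determine the quenched long-time behaviour of the heat kernel of the random walk among i.i.d.\ conductances in $\Z^d$, $d\geq2$, for an arbitrary lower tail of the conductances. The kernel is the sum of a Gaussian term and an explicit contribution of finite traps, each of which enters through its non-exit probability. This gives a necessary and sufficient condition for normal decay of the return probability in every dimension. For $d\geq5$ the condition is that the depth of the smallest trap has a finite moment of order $d(d-4)/(4d-8)$. For polynomial lower tails we obtain the exact decay exponent, and we show that in the anomalous phase the rescaled return probability converges to a stable law of index $d/(2d-4)$.}
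\end{quote}

\section{Introduction}

Section~\ref{sec:model} recalls the model and what is known about its heat kernel. The results are stated in Section~\ref{sec:results} and explained informally in Section~\ref{sec:heur}. Sections~\ref{sec:proof1} and~\ref{sec:proof2} contain the proofs.

\subsection{The heat kernel of the random walk among random conductances}\label{sec:model}

Let $d\geq2$, and let $\om=(\om_{xy})$ be i.i.d.\ random variables with values in $[0,\infty)$, indexed by the nearest-neighbour bonds of $\Z^d$. Their law is denoted by $\Pr$ and the corresponding expectation by $\langle\cdot\rangle$. We assume throughout that
\begin{equation}\label{super}
\Pr(\om_{xy}>0)>p_c(d),
\end{equation}
where $p_c(d)$ is the threshold of bond percolation. The bonds of positive conductance then have a unique infinite cluster $\Ccal$. The {\it random walk among random conductances (RWRC)} is the Markov chain $(X_t)_{t\geq0}$ on $\Ccal$ with generator
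$$
\frac1{\theta(x)}\Delta^\om f(x)=\frac1{\theta(x)}\sum_{y\sim x}\om_{xy}\big(f(y)-f(x)\big).
$$
We treat the two usual speed measures $\theta$ together.
\begin{itemize}
\item[(V)] Variable speed: $\theta\equiv1$. Nothing is assumed beyond \eqref{super}.
\item[(C)] Constant speed: $\theta(x)=\sum_{y\sim x}\om_{xy}$. Here the conductances are assumed to be bounded from above.
\end{itemize}
The discrete-time walk will be reduced to (C). We write $\P^\om_x$ for the law of the walk started at $x$, and $p_t(x,y)=\P_x^\om(X_t=y)/\theta(y)$ for the heat kernel, which is symmetric.

Under \eqref{super} the walk satisfies a quenched central limit theorem with some variance $\sigma^2>0$, see \cite{BP07,M08,BD10,ABDH13}. With $m=\langle\theta(0)\1_{\{0\in\Ccal\}}\rangle$, this suggests that almost surely
\begin{equation}\label{LLT}
\lim_{t\to\infty}t^{d/2}p_t(x,y)=\frac1{m(2\pi\sigma^2)^{d/2}},\qquad x,y\in\Ccal.
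\end{equation}
This holds for percolation clusters \cite{BH09} and, in case (V), for conductances bounded away from zero \cite{BD10}.

Berger, Biskup, Hoffman and Kozma \cite{BBHK08} discovered that \eqref{LLT} can fail. For the discrete-time walk among bounded conductances they proved upper bounds for the return probability of order $n^{-d/2}$ for $d\leq 3$, $n^{-2}\log n$ for $d=4$ and $n^{-2}$ for $d\geq5$. They also constructed laws that come arbitrarily close to the last bound along subsequences. Biskup and Boukhadra \cite{BB12} did the same in $d=4$, and it was shown in \cite{BLRV13} that such anomalous decay forces the returning walk to spend a time of order $n$ in a small region. Annealed anomalies had been found earlier in \cite{FM06}.

The question of which laws are anomalous, and by how much, has mainly been studied for polynomial tails, $\Pr(\om_{xy}\leq\eps)\approx\eps^\gamma$. Boukhadra \cite{B10} proved anomalous decay for $d\geq5$ and small $\gamma$. Boukhadra, Kumagai and Mathieu \cite{BKM15} proved a spatially uniform local limit theorem for $\gamma>1/4$ in case (V) and for $\gamma>d/(8d-4)$ in case (C). The value $1/4$ also marks the localisation of the principal Dirichlet eigenvector in large boxes \cite{F18}. Sufficient conditions for normal decay in more general environments are given in \cite{MO16,BS22,ACSY26}. To our knowledge, neither the critical value of $\gamma$ for the return probability nor the decay exponent below it has been identified.

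Our starting point is the work of K\"onig, Salvi and Wolff \cite{KSW12}, continued in \cite{KW15}. It describes how small conductances confine the walk to a given finite set, and it relates the non-exit probability to the lower tail of the principal Dirichlet eigenvalue. Here the walk moves in the whole lattice, in a typical environment. We show that the non-exit probabilities of finite sets, weighted by the Green function, account for the entire deviation from \eqref{LLT}. Lower tails of finite-volume eigenvalues then decide whether this deviation is visible.

\subsection{Main results}\label{sec:results}

Fix $\kappa\in(0,1]$, so small that (K2) in Section~\ref{sec:prelim} holds. A bond is called {\it strong} if its conductance is at least $\kappa$. Let $\Ccal_\kappa\subset\Ccal$ be the infinite cluster of strong bonds. The components of $D=\Ccal\setminus\Ccal_\kappa$, with respect to bonds of positive conductance, are finite and are called {\it holes}. For a hole $H$ put $r_H=\max\{1,{\rm dist}(0,H)\}$. The norm and inner product of $\ell^2(\Ccal,\theta)$ are written $\|\cdot\|$ and $(\cdot,\cdot)$.

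The Gaussian approximation of the heat kernel is
$$
k_t(x)=\frac1{m(2\pi\sigma^2t)^{d/2}}\,\e^{-|x|^2/(2\sigma^2t)}.
$$
For $d\geq3$ the Green function decays like $a|x|^{2-d}$ with a constant $a>0$, see (K4) below. For $d\geq4$ we define
\begin{equation}\label{vdef}
v_t(x)=-a\,r_H^{2-d}\,\frac{\d}{\d t}\P_x^\om\big(X_{[0,t]}\subset H\big)\qquad\text{if $x$ lies in a hole $H$ with }r_H\leq\sqrt t,
\end{equation}
and $v_t(x)=0$ otherwise. For $d\leq3$ we put $v_t\equiv0$. Finally, for an integer $N>d/2$ and $t\geq1$, let
\begin{equation}\label{SRdef}
S(t)=\|v_t\|^2,\qquad R(t)=t^{-d/2}+\sup_{1\leq s\leq t}\Big(\frac st\Big)^NS(s).
\end{equation}
We call $S$ the {\it trap term}. The function $R$ is an envelope of $t^{-d/2}+S(t)$ that cannot drop abruptly.

\begin{theorem}[Expansion of the heat kernel]\label{thm:exp}
Assume \eqref{super}, and (V) or (C). Almost surely, for every $N>d/2$ and all $x,y\in\Ccal$, as $t\to\infty$,
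\begin{align}
\big\|p_t(x,\cdot)-k_t-v_t\big\|^2&=o(R(t)),\label{exp1}\\
p_{2t}(x,y)&=k_{2t}(0)+S(t)+o(R(t)).\label{exp2}
\end{align}
Moreover, for every $\delta>0$, the set of times at which $p_{2t}(x,y)/(k_{2t}(0)+S(t))$ differs from $1$ by more than $\delta$ has logarithmic density zero.
\end{theorem}

The expansion leads to an explicit criterion. The smallest set that can hold the walk for a long time is a single site in case (V) and a pair of neighbours in case (C). The number of its boundary bonds is
$$
q=2d\quad\text{in case (V)},\qquad q=4d-2\quad\text{in case (C)}.
$$
Let $\zeta$ be the maximum of $q$ independent conductances.

\begin{theorem}[Criterion for normal decay]\label{thm:crit}
Under the assumptions of Theorem~\ref{thm:exp} the following hold.
\begin{enumerate}
\item[(i)] If $d\in\{2,3\}$, then \eqref{LLT} holds almost surely.
\item[(ii)] If $d=4$, then \eqref{LLT} holds almost surely if and only if
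\begin{equation}\label{cond4}
\lim_{\eps\downarrow0}\Pr(\eps<\zeta\leq2\eps)\log\tfrac1\eps=0.
\end{equation}
Otherwise it almost surely fails for all $x,y\in\Ccal$.
\item[(iii)] If $d\geq5$, then \eqref{LLT} holds almost surely if and only if
\begin{equation}\label{cond5}
\big\langle\zeta^{-\alpha_d}\1_{\{\zeta>0\}}\big\rangle<\infty,\qquad\text{where }\alpha_d=\frac{d(d-4)}{4(d-2)}.
\end{equation}
Otherwise, almost surely, $\limsup_{t\to\infty}t^{d/2}p_t(x,y)=\infty$ for all $x,y\in\Ccal$.
\end{enumerate}
\end{theorem}

The numbers $\Pr(2^{-j}<\zeta\leq2^{1-j})$ are summable in $j$, so \eqref{cond4} holds whenever they are eventually monotone. In four dimensions, therefore, only irregular laws are anomalous. In higher dimensions polynomial tails suffice, and for them the anomaly can be described precisely.

\begin{theorem}[Polynomial tails]\label{thm:poly}
Under the assumptions of Theorem~\ref{thm:exp}, let $d\geq5$, and suppose that $\Pr(0<\zeta\leq\eps)=\eps^{\beta+o(1)}$ as $\eps\downarrow0$, for some $\beta\in(0,\infty)$. Put
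$$
\chi=\min\Big\{\frac d2,\ 2+\frac{2d-4}{d}\,\beta\Big\},\qquad\nu=\frac d{2d-4}.
$$
\begin{enumerate}
\item[(i)] Almost surely, $p_t(x,x)=t^{-\chi+o(1)}$ for all $x\in\Ccal$.
\item[(ii)] Suppose that $\Pr(\om_{xy}\leq\eps)\sim c_0\eps^\gamma$ with $c_0,\gamma>0$ and $\beta=q\gamma<\alpha_d$. Then $t^\chi p_t(0,0)$ converges in distribution under $\Pr$ to a one-sided stable law of index $\nu$. That is, for some $c\in(0,\infty)$,
$$
\lim_{t\to\infty}\Big\langle\exp\big\{-s\,t^\chi p_t(0,0)\big\}\Big\rangle=\e^{-cs^\nu},\qquad s\geq0.
$$
\end{enumerate}
\end{theorem}

For positive conductances with $\Pr(\om_{xy}\leq\eps)=\eps^{\gamma+o(1)}$, the critical exponent in $d\geq5$ is thus
$$
\gamma_c=\frac{d-4}{8(d-2)}\quad\text{in case (V)},\qquad\gamma_c=\frac{d(d-4)}{8(d-2)(2d-1)}\quad\text{in case (C)}.
$$
Both values are less than half of the thresholds in \cite{BKM15}, which correspond to $\beta=d/2$. If the conductances have an atom at zero and $\Pr(0<\om_{xy}\leq\eps)=\eps^{\gamma+o(1)}$, then $\beta=\gamma$ and $\gamma_c=\alpha_d$.

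The next corollary transfers all statements about return probabilities to the setting of \cite{BBHK08}.

\begin{cor}[Discrete time]\label{cor:disc}
In case (C), let $P_\om(x,y)=\om_{xy}/\theta(x)$. Almost surely, $P_\om^{2n}(x,x)\sim2\theta(x)p_{2n}(x,x)$ as $n\to\infty$, for all $x\in\Ccal$.
\end{cor}

\begin{proof}
There is a finite measure $\mu$ on $[0,2]$ such that $p_t(x,x)=\int\e^{-\lambda t}\mu(\d\lambda)$ and $P_\om^{2n}(x,x)=\theta(x)\int(1-\lambda)^{2n}\mu(\d\lambda)$. Since the lattice is bipartite, $\mu$ is symmetric about $1$. For $\lambda\leq n^{-2/3}$ we have $(1-\lambda)^{2n}\sim\e^{-2n\lambda}$ uniformly. For $n^{-2/3}<\lambda\leq1$ both functions are at most $\e^{-2n^{1/3}}$. This is negligible, because $p_t(x,x)\geq ct^{-d/2}$ by Lemma~\ref{lem:apriori}.
\end{proof}

We also learn how the walk returns. In the anomalous phase its normalised local times concentrate on a single hole.

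\begin{cor}[The returning walk]\label{cor:bridge}
Fix $\eps\in(0,\frac12]$. The conditional probability
$$
\P_x^\om\big(X_{[\eps t,(2-\eps)t]}\text{ is contained in one hole}\,\big|\,X_{2t}=x\big)
$$
tends to $0$ almost surely if \eqref{LLT} holds. It tends to $1$ in $\Pr$-probability in the situation of Theorem~\ref{thm:poly}(ii).
\end{cor}

Theorem~\ref{thm:exp} is proved in Section~\ref{sec:proof1}. Theorems~\ref{thm:crit} and~\ref{thm:poly} and Corollary~\ref{cor:bridge} are proved in Section~\ref{sec:proof2}.

\subsection{Heuristic derivation}\label{sec:heur}

By symmetry, $p_t(0,x)$ can be computed by running the walk from $x$ to the origin. Let $x$ lie in a hole, with $|x|\ll\sqrt t$. If the walk leaves the hole early, it diffuses and contributes $k_t(x)$. Alternatively, it may stay until shortly before time $t$ and then reach the origin within a time of order $|x|^2$. Integrating over the duration of this last stretch produces the Green function. So the second strategy contributes $a|x|^{2-d}$ times the density of the exit time at $t$, which is \eqref{vdef}. The identity $p_{2t}(0,0)=\|p_t(0,\cdot)\|^2$ then leads to \eqref{exp2}.

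Now consider a smallest trap at $x$ whose largest boundary conductance is $\zeta_x$. Its exit rate is of order $\zeta_x$, and its contribution to $S(t)$ is roughly
$$
|x|^{4-2d}\,\zeta_x^2\,\e^{-ct\zeta_x}.
$$
At time $t=1/\zeta_x$ this exceeds $t^{-d/2}$ when $\zeta_x^{-\alpha_d}\gg|x|^d$. By the Borel--Cantelli lemma, there are infinitely many such traps exactly when \eqref{cond5} fails.

For $d\geq5$ the weights $|x|^{4-2d}$ are summable, so the nearest traps of depth $t$ dominate. For polynomial tails they form approximately a Poisson process on the scale $t^{\beta/d}$. Their total contribution is $t^{-2}(t^{\beta/d})^{4-2d}$ times a stable variable. For $d=4$ all scales up to $\sqrt t$ contribute equally, which explains the logarithm in \eqref{cond4}.

The work lies in showing that no other strategy matters. The decomposition into a strong cluster and holes is taken from \cite{M08,BP07,BBHK08}. The smallest traps are those of \cite{BBHK08,BKM15}, and Green functions were used for lower bounds in \cite{BB12}. Our additional step is to split $p_t(0,\cdot)$ into its harmonic extension from $\Ccal_\kappa$ and a remainder that lives in the holes. The first part is Gaussian by the Poincar\'e inequality and the central limit theorem. In the remainder, the fast modes are controlled by the Dirichlet form, and the slow modes are too sparse to pick up mass at late times. All errors are small compared with the return probability itself at an earlier time, and this allows us to close the estimate.

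\section{Proof of Theorem~\ref{thm:exp}}\label{sec:proof1}

After some preliminaries, we identify the Gaussian part in Section~\ref{sec:gauss} and the trapped part in Section~\ref{sec:trap}. They are combined in Section~\ref{sec:concl}.

\subsection{Preliminaries}\label{sec:prelim}

Let $B(r)=\{x\in\Z^d\colon|x|\leq r\}$. For a cube $Q$, let $CQ$ be the concentric cube with $C$ times the side length. We use four known results.

\begin{itemize}
\item[(K1)] \cite[Theorem 1.1]{ABDH13}. There is $\sigma>0$ such that, almost surely, for every $z\in\Ccal$ the law of $X_t/\sqrt t$ under $\P_z^\om$ converges to the centred normal law with covariance $\sigma^2{\rm Id}$.

\item[(K2)] \cite[Proposition 2.3]{BP07} and \cite[Theorems 8.18 and 8.21]{G99}. For all sufficiently small $\kappa$ the strong bonds percolate, and the following holds. The probability that the origin lies in a hole, or in a finite cluster of positive conductances, of diameter at least $n$ is at most $C\e^{-cn}$.

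\item[(K3)] \cite[Section 2]{B04}, transferred from intrinsic balls to cubes by \cite{AP96}. A cube $Q$ of side $n$ is {\it regular} with probability at least $1-C\e^{-n^c}$. This means that $|\Ccal_\kappa\cap Q|\geq cn^d$ and that, for all functions $f$,
$$
\sum_{x\in\Ccal_\kappa\cap3Q}(f(x)-f_Q)^2\leq Cn^2\sum_{\text{strong }\{x,y\}\subset\Ccal_\kappa\cap CQ}(f(x)-f(y))^2,
$$
where $f_Q$ is the arithmetic mean of $f$ over $\Ccal_\kappa\cap Q$.

\item[(K4)] \cite[Theorem 1.2]{ABDH13}. Let $d\geq3$ and $G(x,y)=\int_0^\infty p_t(x,y)\,\d t$, which does not depend on $\theta$. There is $a>0$ such that, almost surely, $G(z,y)\sim a|y|^{2-d}$ as $y\to\infty$ in $\Ccal$, for every $z\in\Ccal$. Moreover, there are random variables $\xi_x$ with $\Pr(x\in\Ccal,\xi_x\geq n)\leq C\e^{-n^c}$ such that $G(x,y)\leq C|x-y|^{2-d}$ for $x,y\in\Ccal$ with $|x-y|\geq\max\{\xi_x,\xi_y\}$.
\end{itemize}

Note that $\theta\leq C$ everywhere and $\theta\geq\kappa$ on $\Ccal_\kappa$. We write $\theta(U)=\sum_{x\in U}\theta(x)$ and
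$$
\Ecal(f)=\sum_{\{x,y\}\subset\Ccal}\om_{xy}(f(x)-f(y))^2.
$$

Let $A$ be the operator $-\theta^{-1}\Delta^\om$ on $\ell^2(D,\theta)$ with zero boundary condition. It is a direct sum of positive definite matrices $A_H$, one for each hole. The operators $\e^{-tA}$ and $(1+tA)^{-1}$ preserve positivity, and $\P_x^\om(X_{[0,t]}\subset H)=\e^{-tA}\1_H(x)$. Functions of $A$ act on the restriction of a function to $D$, and the result is extended by zero. Let $\lambda(H)$ be the smallest eigenvalue of $A_H$. We write $\lambda(x)=\lambda(H)$ for $x\in H$, and $D_\eps=\{x\in D\colon\lambda(x)\leq\eps\}$.

For $f\colon\Ccal\to\R$, let $\Pi f$ be the function that equals $f$ on $\Ccal_\kappa$ and is harmonic in $D$. Put
$$
Ff(x)=\frac1{\theta(x)}\sum_{y\in\Ccal_\kappa,\,y\sim x}\om_{xy}f(y),\qquad x\in D.
$$
Then $F$ preserves positivity, and $F1\leq C$ because the bonds leaving a hole are not strong. On $D$ we have $\theta^{-1}\Delta^\om f=Ff-Af$, and hence $Ff=A\Pi f$. In each hole $\Pi f$ and $f-\Pi f$ are orthogonal for the Dirichlet form, so that
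\begin{equation}\label{energy}
\big(f-\Pi f,A(f-\Pi f)\big)\leq\Ecal(f).
\end{equation}

For the rest of Section~\ref{sec:proof1} we fix a typical $\om$, a starting point $z\in\Ccal$ and an integer $N>d/2$. Constants may depend on these. They do not depend on $t$ or on the auxiliary parameters $\eps,\delta,K,M$, unless a subscript says so. The symbol $o(\cdot)$ refers to $t\to\infty$ with the auxiliary parameters fixed.

By (K2), (K3) and the Borel--Cantelli lemma, for all large $n$ every hole meeting $B(n)$ has diameter at most $\log^2n$, and every cube of side $n$ in $B(n^{5d+10})$ is regular. In particular, $r_H\leq1+|x|\leq Cr_H$ for $x\in H$. Since $\Pr(0\in D_\eps)\to0$ as $\eps\downarrow0$, the ergodic theorem gives
\begin{equation}\label{sparse}
\big|D_{K/t}\cap B(M\sqrt t)\big|=o(t^{d/2})\qquad\text{for all }K,M>0.
\end{equation}
We abbreviate
$$
u_t=p_t(z,\cdot),\qquad P(t)=\|u_t\|^2=p_{2t}(z,z).
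$$

\begin{lemma}\label{lem:apriori}
The function $P$ is nonincreasing. For all large $t$ we have $\Ecal(u_t)\leq P(t/2)/t$ and $P(t)\geq ct^{-d/2}$, and
\begin{equation}\label{far}
\sup_{s\leq t}\Pi u_s(x)\leq\e^{-|x|^{1/2}}\qquad\text{for }|x|\geq t^2.
\end{equation}
\end{lemma}

\begin{proof}
By the spectral theorem, $P(t)=\int\e^{-2\lambda t}\mu(\d\lambda)$ and $\Ecal(u_t)=\int\lambda\e^{-2\lambda t}\mu(\d\lambda)$ for a finite measure $\mu$ on $[0,\infty)$. This gives the first two claims. The third follows from (K1) and the Cauchy--Schwarz bound $\P_z^\om(|X_t|\leq\sqrt t)^2\leq Ct^{d/2}P(t)$.

Choose $M_0$ with $\Pr(\om_{xy}>M_0)<1/(2d)$. For large $n$, the clusters of bonds with $\om_{xy}>M_0$ that meet $B(n)$ have diameter at most $\log^2n$. To leave $B(n)$, the walk must therefore make at least $cn/\log^2n$ jumps along other bonds, and such jumps occur at a bounded rate. The probability of leaving $B(n)$ by time $t$ is thus at most $\exp\{Ct-cn/\log^2n\}$. Now $\Pi u_s(x)$ is an average of values $u_s(y)\leq\kappa^{-1}\P_z^\om(X_s=y)$ with $y\in\Ccal_\kappa$ and $|y|>|x|/2$. This proves \eqref{far}.
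\end{proof}

\subsection{The Gaussian part}\label{sec:gauss}

\begin{lemma}\label{lem:gauss}
We have $\|\Pi u_t-k_t\|^2=o(P(t/2))$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$. Let $n=\lfloor t^{1/(2d+4)}\rfloor$, and let $\ell$ be a multiple of $n$ with $\ell\sim\delta\sqrt t$. Tile $\Z^d$ by the large cubes $\ell j+[0,\ell)^d$, $j\in\Z^d$, and subdivide them into small cubes of side $n$. Let $\Lambda$ be the union of the large cubes meeting $B(t^2)$. For large $t$, all small and large cubes in $\Lambda$ are regular. Let $w$ and $W$ be the functions that equal $(u_t)_Q$ on each small, respectively large, cube $Q\subset\Lambda$, and that vanish outside $\Lambda$.

If $x$ lies in a small cube $Q\subset\Lambda$, then $\Pi u_t(x)$ is an average of values of $u_t$ on $\Ccal_\kappa\cap3Q$. Hence $(\Pi u_t(x)-w(x))^2$ is bounded by the left-hand side in (K3). Summing over $x$ and using \eqref{far} outside $\Lambda$, we get
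$$
\|\Pi u_t-w\|^2\leq Cn^{d+2}\Ecal(u_t)+o(t^{-d/2})=o(P(t/2)).
$$
Jensen's inequality in the small cubes and (K3) in the large cubes give
$$
\|w-W\|^2\leq C\sum_{y\in\Ccal_\kappa\cap\Lambda}(u_t(y)-W(y))^2\leq C\ell^2\Ecal(u_t).
$$
Therefore, for large $t$,
\begin{equation}\label{g1}
\|\Pi u_t-W\|^2\leq C\delta^2P(t/2).
\end{equation}
Jensen's inequality also gives $\|W\|^2\leq CP(t)$. So $h=u_t-\Pi u_t$ satisfies $\|h\|^2\leq CP(t/2)$.

Let $\mathsf M$ be the orthogonal projection onto the functions that are constant on each large cube meeting $B(M\sqrt t)$ and vanish elsewhere. On a large cube $Q$ we have $0\leq W\leq C\ell^{-d}\P_z^\om(X_t\in Q)$, and thus
$$
\|W-\mathsf MW\|^2\leq C\ell^{-d}\,\P_z^\om(|X_t|>M\sqrt t)^2.
$$
On each of the boundedly many large cubes $Q$ meeting $B(M\sqrt t)$, the value of $\mathsf Mu_t$ is $\P_z^\om(X_t\in Q)/\theta(\Ccal\cap Q)$. By (K1) and the ergodic theorem, this is asymptotically the average of $k_t$ over $Q$. We may therefore choose $M=M(\delta)$ such that, for large $t$,
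\begin{equation}\label{g2}
\|W-\mathsf MW\|^2+\|\mathsf Mu_t-k_t\|^2\leq C\delta^2t^{-d/2}.
\end{equation}

The function $h$ vanishes on $\Ccal_\kappa$. By \eqref{energy}, $\|h\1_{D\setminus D_{K/t}}\|^2\leq P(t/2)/K$. By the Cauchy--Schwarz inequality and \eqref{sparse}, $\|\mathsf M(h\1_{D_{K/t}})\|\leq o(1)\|h\|$. As $K$ is arbitrary, $\|\mathsf Mh\|^2=o(P(t/2))$. We insert this, \eqref{g1} and \eqref{g2} into
$$
\Pi u_t-k_t=(1-\mathsf M)(\Pi u_t-W)+(W-\mathsf MW)-\mathsf Mh+(\mathsf Mu_t-k_t)
$$
and let $\delta\downarrow0$.
\end{proof}

\subsection{The trapped part}\label{sec:trap}

Fix $\eps\in(0,\frac12]$, and put
$$
\tau=\eps t,\qquad\psi_t=\e^{-(t-\tau)A}u_\tau.
$$
This is the contribution to $u_t$ of the paths that stay in one hole during $[\tau,t]$. In each hole we have $\partial_su_s=-Au_s+Fu_s$. Duhamel's formula gives, on $D$,
\begin{equation}\label{duhamel}
u_t-\psi_t=\int_\tau^tA\e^{-(t-s)A}\Pi u_s\,\d s,\qquad\psi_t=\e^{-tA}u_0+\int_0^\tau\e^{-(t-s)A}Fu_s\,\d s.
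\end{equation}
The term $\e^{-tA}u_0$ lives in at most one hole and is exponentially small.

\begin{lemma}\label{lem:late}
We have $\|u_t-k_t-\psi_t\|^2=o(P(\tau/2))$.
\end{lemma}

\begin{proof}
Let $\mathsf Q$ be the spectral projection of $A$ for the interval $[0,K/t]$. With $h=u_t-\Pi u_t$,
$$
h-\psi_t=(1-\mathsf Q)h-(1-\mathsf Q)\psi_t+\mathsf Q(u_t-\psi_t)-\mathsf Q\Pi u_t.
$$
By \eqref{energy}, the first term has norm at most $(P(t/2)/K)^{1/2}$. The second has norm at most $\e^{-K/2}P(\tau)^{1/2}$. Since $\mathsf Qf$ depends only on the values of $f$ on $D_{K/t}$, \eqref{duhamel} bounds the norm of the last two terms by
$$
(K+1)\sup_{\tau\leq s\leq t}\|\1_{D_{K/t}}\Pi u_s\|\leq(K+1)\sup_{\tau\leq s\leq t}\Big(\|\1_{D_{K/t}}k_s\|+\|\Pi u_s-k_s\|\Big).
$$
This is $o(P(\tau/2)^{1/2})$ by \eqref{sparse} and Lemma~\ref{lem:gauss}. Letting $K\to\infty$ shows that $\|h-\psi_t\|^2=o(P(\tau/2))$. Another application of Lemma~\ref{lem:gauss} ends the proof.
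\end{proof}

In the rest of this subsection $d\geq4$. We put
$$
g=\int_0^\tau u_s\,\d s,\qquad\hat g=\int_0^\infty\e^{-s/t}u_s\,\d s.
$$
Then $g\leq\e\hat g$ and $\sum_x\theta(x)\hat g(x)\leq t$. By (K4), both $g(x)$ and $\hat g(x)$ are at most $G(z,x)\leq C(1+|x|)^{2-d}$. We first show that sites of $\Ccal_\kappa$ well inside $B(\sqrt t)$ are visited mainly before time $\tau$.

\begin{lemma}\label{lem:green}
There is $r_0$ such that, for $y\in\Ccal_\kappa$ with $r_0\leq|y|\leq\sqrt t$,
$$
0\leq G(z,y)-g(y)\leq C_\eps t^{-1/2}|y|^{3-d}.
$$
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma, $\xi_x\leq C(1+|x|)^{1/(2d)}$ on $\Ccal$. For large $|y|$, (K4) therefore gives $G(x,y)\leq C|x-y|^{2-d}$ whenever $|x-y|\geq|y|^{1/d}$.

The function $G(\cdot,y)$ is the potential of the unit current from $y$ to infinity, so it changes by at most $1/\kappa$ along a strong bond. A self-avoiding strong path from $y$ reaches distance $|y|^{1/d}$ from $y$ within $C|y|$ steps. It follows that $G(x,y)\leq G(y,y)\leq C|y|$ for all $x$.

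By the resolvent identity,
$$
(1-\e^{-\eps})\big(G(z,y)-g(y)\big)\leq G(z,y)-\hat g(y)=\frac1t\sum_x\theta(x)\hat g(x)G(x,y).
$$
The sites with $|x|>2\sqrt t$ contribute at most $Ct^{1-d/2}$. The at most $C|y|$ sites with $|x-y|<|y|^{1/d}$ contribute at most $Ct^{-1}|y|^{4-d}$. The others contribute at most
$$
\frac Ct\sum_{|x|\leq2\sqrt t}(1+|x|)^{2-d}(1+|x-y|)^{2-d}\leq\frac Ct\,|y|^{4-d}\log\frac{4\sqrt t}{|y|}.
$$
Each of the three bounds is at most $Ct^{-1/2}|y|^{3-d}$.
\end{proof}

\begin{lemma}\label{lem:early}
We have $\limsup_{t\to\infty}R(t)^{-1/2}\|\psi_t-v_t\|\leq C\eps$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the function on $D$ that equals $ar_H^{2-d}\1_{\{r_H\leq\sqrt t\}}$ on $H$. Put $f=A\Gamma=\Gamma\,F1$, so that $f\geq0$ and $v_t=\e^{-tA}f$. We use the positivity preserving operator $J=(1+tA)^{-N}$.

\smallskip\noindent
{\it Step 1: $\|Jf\|^2\leq CR(t)$.} For $y\geq0$ we have $(1+y)^{-2N}\leq C\sum_{j\geq0}4^{-Nj}\exp\{-2^{1-j}y\}$. Hence
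$$
\|Jf\|^2\leq C\sum_{j\geq0}4^{-Nj}\big\|\e^{-2^{-j}tA}f\big\|^2.
$$
For $1\leq s\leq t$ we apply $\|A\e^{-sA}\1_H\|^2\leq s^{-2}\theta(H)$ to the holes with $r_H>\sqrt s$. This gives
$$
\|\e^{-sA}f\|^2\leq S(s)+\frac C{s^2}\sum_{\sqrt s\leq|x|\leq C\sqrt t}|x|^{4-2d}\leq S(s)+Cs^{-d/2}\log\frac{2t}s\leq C\Big(\frac ts\Big)^NR(t).
$$
For $s<1$ we use $\|\e^{-sA}f\|^2\leq\|f\|^2\leq C\log t$. Summing over $j$ proves the claim.

\smallskip\noindent
{\it Step 2: for each $\delta>0$, the holes with $r_H>\delta\sqrt t$ contribute $o(t^{-d/2})$ to $\|Jf\|^2$ and to $\|JFg\|^2$.} Let $M\geq1$. On a hole with $\delta\sqrt t<r_H\leq M\sqrt t$, both $f$ and $Fg$ lie between $0$ and $C_\delta t^{1-d/2}A\1_H$. Also, $\|JA\1_H\|^2\leq t^{-2}\theta(H)\min\{1,(t\lambda(H))^{-2}\}$. By \eqref{sparse}, these holes contribute at most
$$
C_\delta t^{-d}\sum_{x\in D\cap B(2M\sqrt t)}\min\{1,(t\lambda(x))^{-2}\}=o(t^{-d/2}).
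$$
On holes with $r_H>M\sqrt t$ we have $f=0$. The identity $(t^{-1}+A)\hat g=F\hat g+u_0$ on $D$ shows that $0\leq(1+tA)^{-1}Fg\leq\e\hat g/t$. These holes therefore contribute at most
$$
\frac{\e^2}{t^2}\sum_{|x|>M\sqrt t}\theta(x)\hat g(x)^2\leq\frac Ct(M\sqrt t)^{2-d}=CM^{2-d}t^{-d/2}
$$
to $\|JFg\|^2$. Now let $M\to\infty$.

\smallskip\noindent
{\it Step 3: $\|J(Fg-f)\|^2=o(R(t))$.} Let $\delta\in(0,\frac12)$. By (K4) and Lemma~\ref{lem:green}, there is $r_1=r_1(\delta)$ such that $|Fg-f|\leq C_\eps\delta f$ on all holes with $r_1\leq r_H\leq\delta\sqrt t$. By positivity and Step~1, these holes contribute at most $C_\eps\delta^2R(t)$. The finitely many holes with $r_H<r_1$ contribute $O(t^{-2N})$. The remaining ones are covered by Step~2. Now let $\delta\downarrow0$.

Since $\|\e^{-tA}(1+tA)^N\|\leq C$, we conclude that, for large $t$,
\begin{equation}\label{step3}
\|\e^{-tA}Fg-v_t\|^2=o(R(t)),\qquad\|JFg\|^2\leq CR(t).
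\end{equation}

\smallskip\noindent
{\it Step 4: removal of the entrance time.} Let $\varphi\in\ell^2(D,\theta)$ with $\|\varphi\|=1$, and put
$$
\varphi^*=\int_0^\tau\big|(1+tA)^NA\e^{-(t-r)A}\varphi\big|\,\d r.
$$
Then $\|\varphi^*\|\leq C\eps$. For all $s\in[0,\tau]$ we have the pointwise bound $|(\e^{-(t-s)A}-\e^{-tA})\varphi|\leq J\varphi^*$. Since $Fu_s\geq0$, \eqref{duhamel} yields
$$
\big|\big(\psi_t-\e^{-tA}u_0-\e^{-tA}Fg,\varphi\big)\big|\leq\int_0^\tau(Fu_s,J\varphi^*)\,\d s=(JFg,\varphi^*)\leq C\eps\|JFg\|.
$$
Together with \eqref{step3}, this proves the lemma.
\end{proof}

\subsection{End of the proof}\label{sec:concl}

We first prove \eqref{exp1} for $d\leq3$. Let $\mu(t)=\sup_{s\leq t}s^{d/4}P(s)^{1/2}$. By Lemma~\ref{lem:gauss}, $\|\Pi u_s\|\leq CP(s/2)^{1/2}$ for large $s$. By \eqref{far} and $\Pi u_s\leq1/\kappa$, the norm $\|\Pi u_s\|$ is bounded on bounded time intervals. So \eqref{duhamel} and $F=A\Pi$ give
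$$
\|\psi_t\|\leq\|\e^{-tA}u_0\|+\frac Ct\int_0^{\eps t}\|\Pi u_s\|\,\d s\leq\frac Ct+C\eps^{1-d/4}\mu(t)\,t^{-d/4}.
$$
With Lemma~\ref{lem:late} we obtain
$$
t^{d/4}\|u_t-k_t\|\leq\big(C\eps^{1-d/4}+o(1)\big)\mu(t).
$$
Taking $\eps$ small shows that $\mu$ is bounded. Letting $\eps\downarrow0$ then gives \eqref{exp1}.

For $d\geq4$, Lemmas~\ref{lem:late} and~\ref{lem:early} give
\begin{equation}\label{boot}
\|u_t-k_t-v_t\|\leq(C\eps+o(1))R(t)^{1/2}+o\big(P(\eps t/2)^{1/2}\big).
\end{equation}
With $\eps=\frac12$ this implies $P(t)\leq CR(t)+o(P(t/4))$. The function $t^NR(t)$ is nondecreasing. So the locally bounded function $Y=P/R$ satisfies $Y(t)\leq C+\frac12Y(t/4)$ for large $t$, and it is therefore bounded. Consequently $P(\eps t/2)\leq C_\eps R(t)$, and \eqref{exp1} follows from \eqref{boot} by letting $\eps\downarrow0$. In view of Lemma~\ref{lem:late}, we have also shown, in all dimensions and for every $\eps\in(0,\frac12]$, that
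\begin{equation}\label{psiv}
\|\psi_t-v_t\|^2=o(R(t)).
\end{equation}

We turn to \eqref{exp2}. By \eqref{exp1},
$$
p_{2t}(x,y)=\big(p_t(x,\cdot),p_t(y,\cdot)\big)=\|k_t+v_t\|^2+o(R(t)).
$$
The ergodic theorem gives $\|k_t\|^2\sim k_{2t}(0)$. The mixed term satisfies
$$
0\leq(k_t,v_t)\leq Ct^{-d/2-1}\sum_{x\in D\cap B(2\sqrt t)}(1+|x|)^{2-d}\min\{1,(t\lambda(x))^{-1}\}.
$$
The sites in $B(\delta\sqrt t)$ contribute at most $C\delta^2t$ to the sum, and the others contribute $o(t)$ by \eqref{sparse}. So $(k_t,v_t)=o(t^{-d/2})$, and \eqref{exp2} follows.

Since $t^NR(t)$ increases to infinity, \eqref{exp2} implies that, for large $t$,
\begin{equation}\label{envelope}
c\,t^NR(t)\leq\sup_{1\leq s\leq t}s^Np_{2s}(x,y)\leq C\,t^NR(t).
\end{equation}
The function $\phi(s)=-\log P(\e^s)$ is continuous and nondecreasing, and $\phi(s)\leq ds/2+C$. By Riesz's rising sun lemma, the set of $s\in[0,T]$ such that $\phi(s)-\phi(s')>N(s-s')$ for some $s'\in[0,s)$ has Lebesgue measure at most $(\phi(T)-\phi(0))/N$. Thus $\sup_{1\leq s\leq t}s^NP(s)=t^NP(t)$ outside a set of times of upper logarithmic density at most $d/(2N)$. Outside this set, \eqref{envelope} gives $R(t)\leq CP(t)$, and \eqref{exp2} becomes an asymptotic equivalence. As $N$ is arbitrary, the last assertion of Theorem~\ref{thm:exp} follows.\qed

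\section{Proofs of Theorems~\ref{thm:crit} and~\ref{thm:poly}}\label{sec:proof2}

It remains to analyse the trap term for $d\geq4$. We bound it from below in Section~\ref{sec:lower} and from above in Section~\ref{sec:upper}. The almost sure results follow in Section~\ref{sec:as}, and the limit law is derived in Section~\ref{sec:stable}. For $d\geq5$ we will use that $\nu<1$, $\alpha_d<d/2$ and $2+\alpha_d/\nu=d/2$.

\subsection{Proof of the lower bounds}\label{sec:lower}

\begin{lemma}\label{lem:lower}
The following hold almost surely.
\begin{enumerate}
\item[(i)] If $d=4$ and \eqref{cond4} fails, then $\limsup_{t\to\infty}t^2S(t)>0$.
\item[(ii)] If $d\geq5$ and \eqref{cond5} fails, then $\limsup_{t\to\infty}t^{d/2}S(t)=\infty$.
\item[(iii)] Under the assumptions of Theorem~\ref{thm:poly} with $\beta<\alpha_d$, we have $S(t)\geq t^{-\chi+o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
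In all three cases $\Pr(\om_{xy}<\kappa)>0$. Let $U_x=\{x\}$ in case (V) and $U_x=\{x,x+(1,0,\dots,0)\}$ in case (C). Call $x$ a {\it cell} if $U_x$ is a connected component of the graph of strong bonds and all lattice neighbours of $U_x$ lie in $\Ccal_\kappa$. The set of cells is measurable with respect to the $\sigma$-field $\Gcal$ generated by the set of strong bonds.

The origin is a cell with positive probability. Indeed, with positive probability an infinite strong path starts on the boundary of a fixed large box and uses no bond of the box, and the bonds of the box may be prescribed independently of this. By the ergodic theorem, the cells have a positive density.

For a cell $x$, let $\zeta_x$ be the largest of the $q$ boundary conductances of $U_x$. Different cells have disjoint sets of boundary bonds. Given $\Gcal$, the $\zeta_x$ are therefore independent and distributed as $\zeta$ conditioned on $\{\zeta<\kappa\}$.

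If $\zeta_x>0$, then $U_x$ is a hole, and $c\zeta_x\leq\lambda(U_x)\leq C\zeta_x$. Here the upper bound comes from the test function $\1_{U_x}$. For the lower bound, keep in the Dirichlet form only the largest boundary bond and, in case (C), the strong inner bond. The normalised principal eigenfunction $\varphi\geq0$ satisfies $(\varphi,\1_{U_x})^2\geq\min_{U_x}\theta\geq\kappa$. It follows that
\begin{equation}\label{cells}
S(t)\geq c\sum_{\text{cells }x\colon1\leq|x|\leq\sqrt t}|x|^{4-2d}\,\zeta_x^2\,\e^{-Ct\zeta_x}.
\end{equation}

(i) Choose $\eps_j\downarrow0$ with $\Pr(\eps_j<\zeta\leq2\eps_j)\log(1/\eps_j)\geq c$, and let $t_j=1/\eps_j$. By \eqref{cells}, $t_j^2S(t_j)$ is at least a constant times
$$
\sum_{\text{cells }x\colon1\leq|x|\leq\sqrt{t_j}}|x|^{-4}\1_{\{\eps_j<\zeta_x\leq2\eps_j\}}.
$$
Given $\Gcal$, the mean of this sum stays bounded away from zero, while its variance is at most $C\Pr(\eps_j<\zeta\leq2\eps_j)\to0$. Chebyshev's inequality gives the claim.

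(ii) Let $K\geq1$. Since \eqref{cond5} fails and the cells have a positive density, the conditional probabilities of the events $\{K|x|^d\leq\zeta_x^{-\alpha_d}<\infty\}$ have an infinite sum over the cells. So infinitely many of these events occur. For such a cell, $t=1/\zeta_x$ satisfies $|x|\leq\sqrt t$, and \eqref{cells} gives
$$
t^{d/2}S(t)\geq c\big(t^{\alpha_d}|x|^{-d}\big)^{1/\nu}\geq cK^{1/\nu}.
$$

(iii) Let $\delta>0$ with $\beta/d+\delta<\frac12$. Given $\Gcal$, the number of cells with $1\leq|x|\leq2^{j(\beta/d+\delta)}$ and $2^{-j(1+\delta)}<\zeta_x\leq2^{-j}$ is binomial with mean $2^{j(d\delta+o(1))}$. Almost surely it is positive for all large $j$. For $2^{j-1}\leq t\leq2^j$, \eqref{cells} then gives $S(t)\geq ct^{-\chi-2d\delta}$. Now let $\delta\downarrow0$.
\end{proof}

\subsection{Proof of the upper bounds}\label{sec:upper}

We need to locate all small eigenvalues of a hole, not only the principal one. The following elementary inequality of Cheeger type does this. For a finite set $U$, let $\partial U$ be the set of bonds with exactly one end in $U$, and let $\om(\partial U)$ be their total conductance.

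\begin{lemma}\label{lem:cut}
Let $H$ be a hole with $n$ sites, and let $\lambda$ be an eigenvalue of $A_H$. Then there is a nonempty $U\subset H$ with
$$
n^{-2}\lambda\leq\frac{\om(\partial U)}{\theta(U)}\leq n^2\lambda.
$$
\end{lemma}

\begin{proof}
Let $\varphi$ be a real normalised eigenfunction. Write $\varphi=\sum_{i}a_i\1_{U_i}$ with at most $n$ terms, using the sets $\{\varphi\geq s\}$, $s>0$, with positive coefficients and the sets $\{\varphi\leq s\}$, $s<0$, with negative coefficients. At each site all terms have the same sign, and so do their increments along each bond. Hence $a_i^2\theta(U_i)\leq1$ and $a_i^2\om(\partial U_i)\leq\lambda$ for every $i$.

Since $\sum_ia_i(\varphi,\1_{U_i})=1$, some $i$ satisfies $a_i(\varphi,\1_{U_i})\geq1/n$. For this $i$ we get $a_i^2\theta(U_i)\geq n^{-2}$, and
$$
a_i^2\om(\partial U_i)=a_i^2(\1_{U_i},A\1_{U_i})\geq\lambda a_i^2(\varphi,\1_{U_i})^2\geq\lambda n^{-2}.
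$$
The four inequalities together give the claim.
\end{proof}

Suppose that $\lambda<1/(2n^2)$. In case (C) the set $U$ then satisfies $\om(\partial U)<\theta(U)/2$. It therefore contains a bond, and its largest inner conductance lies between $\theta(U)/(4dn)$ and $\theta(U)$. Every axis-parallel line meeting $U$ carries at least two bonds of $\partial U$. So $|\partial U|\geq q$ in both cases. Equality holds only for a single site in case (V), and only for a pair of neighbours in case (C).

By a {\it tuple} $b$ of $H$ we mean $q$ distinct bonds $b_1,\dots,b_q$ touching $H$, together with a further such bond $b_0$ in case (C). Put $\zeta(b)=\max_{1\leq i\leq q}\om_{b_i}$. Put $\vartheta(b)=1$ in case (V) and $\vartheta(b)=\om_{b_0}$ in case (C). Call $b$ {\it proper} if $\zeta(b)$ and $\vartheta(b)$ are positive. We apply this to the $q$ largest bonds of $\partial U$ and the largest inner bond of $U$. It follows that every eigenvalue $\lambda<1/(2n^2)$ is within a factor $Cn^3$ of $\zeta(b)/\vartheta(b)$ for some proper tuple $b$. With $\Psi(y)=\min\{y,1/y\}$, and since $\vartheta\leq C$, we obtain
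\begin{align}
\frac1{\lambda(H)}&\leq Cn^3\max\Big\{1,\ \max_{b\text{ proper}}\frac1{\zeta(b)}\Big\},\label{ev1}\\
\max_{\lambda\in{\rm spec}(A_H)}\Psi(s\lambda)&\leq Cn^3\Big(\frac1s+\sum_{b\text{ proper}}\Psi\Big(\frac{s\,\zeta(b)}{\vartheta(b)}\Big)\Big),\qquad s>0.\label{ev2}
\end{align}

Let $\Fcal$ be the $\sigma$-field recording the {\it type} of every bond, that is, whether its conductance lies in $\{0\}$, $(0,\kappa)$ or $[\kappa,\infty)$. The holes are $\Fcal$-measurable. Given $\Fcal$, the joint law of any $q+1$ conductances is bounded by a constant times their unconditional law. A hole has at most $(2dn)^{q+1}$ tuples, and by (K2) the size of the hole containing the origin has all moments. These facts allow us to take expectations in \eqref{ev1} and \eqref{ev2}.

\begin{lemma}\label{lem:upper}
The following hold almost surely.
\begin{enumerate}
\item[(i)] If $d=4$ and \eqref{cond4} holds, then $S(t)=o(t^{-2})$.
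\item[(ii)] If $d\geq5$, $\alpha>0$ and $\langle\zeta^{-\alpha}\1_{\{\zeta>0\}}\rangle<\infty$, then $S(t)=o(t^{-2-\alpha/\nu})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $x$ in a hole $H$ and $j\geq1$, let $Y_{x,j}=\max_{\lambda\in{\rm spec}(A_H)}\Psi(2^j\lambda)$. Let $Y_{x,j}=0$ for $x\notin D$. For large $j$ and $2^j\leq t\leq2^{j+1}$,
$$
t^2S(t)\leq C(\om)Z_j,\qquad\text{where }Z_j=\sum_{|x|\leq2^j}(1+|x|)^{-4}Y_{x,j}.
$$
We show that $\langle Z_j\rangle\to0$ and $\sum_j{\rm Var}(Z_j)<\infty$. Together these give $Z_j\to0$ almost surely.

Splitting the event $\{0<\zeta\leq s^{-1/2}\}$ dyadically, we get from \eqref{cond4} that
$$
\big\langle\Psi(s\zeta)\1_{\{\zeta>0\}}\big\rangle\leq s^{-1/2}+C\sup_{\eps\leq s^{-1/2}}\Pr(\eps<\zeta\leq2\eps)=o(1/\log s),\qquad s\to\infty.
$$
For a fixed tuple, $\vartheta(b)$ is bounded and independent of $\zeta(b)$. So \eqref{ev2} yields $\langle Y_{0,j}\rangle=o(1/j)$, and hence $\langle Z_j\rangle\to0$.

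For the variance, note that $\sum_jY_{x,j}^2\leq C|H|$ for $x\in H$. Let $Y_{x,j}^{\ell}$ be the value of $Y_{x,j}$ after all bonds not contained in $x+[-\ell,\ell]^d$ have been given conductance $\kappa$. The two values agree unless $x$ lies in a hole or a finite cluster of diameter at least $\ell-2$. Since $\sum_j(Y_{x,j}^\ell)^2\leq C\ell^d$, (K2) gives $\sum_j\langle(Y_{x,j}-Y_{x,j}^\ell)^2\rangle\leq C\e^{-c\ell}$. The approximations at $x$ and $y$ are independent if $\ell<|x-y|_\infty/2$. By the Cauchy--Schwarz inequality,
$$
\sum_j|{\rm Cov}(Y_{x,j},Y_{y,j})|\leq C\e^{-c|x-y|}.
$$
Therefore $\sum_j{\rm Var}(Z_j)\leq C\sum_{x,y}(1+|x|)^{-4}(1+|y|)^{-4}\e^{-c|x-y|}<\infty$.

(ii) We have
$$
t^{2+\alpha/\nu}S(t)\leq C(\om)\sum_{x\in D}(1+|x|)^{-d/\nu}\sup_{\lambda\geq\lambda(x)}t^{2+\alpha/\nu}\lambda^2\e^{-2\lambda t}.
$$
Each supremum tends to zero and is bounded by $CY_x$, where $Y_x=\lambda(x)^{-\alpha/\nu}\1_{\{x\in D\}}$. By \eqref{ev1}, $\langle Y_0^\nu\rangle<\infty$. As $\nu<1$,
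$$
\sum_x\big\langle\min\{1,(1+|x|)^{-d/\nu}Y_x\}\big\rangle\leq C\langle Y_0^\nu\rangle<\infty.
$$
So $\sum_x(1+|x|)^{-d/\nu}Y_x$ is almost surely finite, and dominated convergence applies.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:crit} and~\ref{thm:poly}(i)}\label{sec:as}

If $S(t)=o(t^{-d/2})$, then $R(t)=O(t^{-d/2})$, and \eqref{exp2} gives \eqref{LLT}. This covers $d\leq3$, where $S=0$. By Lemma~\ref{lem:upper}, it also shows that \eqref{cond4} and \eqref{cond5} are sufficient.

Conversely, suppose that $t^{d/2}p_t(x,y)$ is bounded for one pair $x,y\in\Ccal$. Then $R(t)=O(t^{-d/2})$ by \eqref{envelope}, and so $t^{d/2}S(t)$ is bounded. If the limit in \eqref{LLT} holds for this pair, then \eqref{exp2} even gives $t^{d/2}S(t)\to0$. Parts (i) and (ii) of Lemma~\ref{lem:lower} now complete the proof of Theorem~\ref{thm:crit}.

Under the assumptions of Theorem~\ref{thm:poly}, Lemma~\ref{lem:upper}(ii) applies to every $\alpha<\beta$. Together with Lemma~\ref{lem:lower}(iii), this shows that $R(t)=t^{-\chi+o(1)}$. The upper bound for $p_{2t}(x,x)$ follows from \eqref{envelope}.

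For the lower bound, apply \eqref{envelope} at time $T=t^{1+\delta}$. The supremum is $T^{N-\chi+o(1)}$, and the times $s\leq t$ contribute only $t^{N-\chi+o(1)}$. By monotonicity,
$$
T^Np_{2t}(x,x)\geq\sup_{t\leq s\leq T}s^Np_{2s}(x,x)=T^{N-\chi+o(1)}.
$$
Letting $\delta\downarrow0$ proves Theorem~\ref{thm:poly}(i).\qed

\subsection{Proof of the stable limit}\label{sec:stable}

We work under the assumptions of Theorem~\ref{thm:poly}(ii). All conductances are now positive, so no bond touches two holes. The matrices $A_H$ are therefore independent given $\Fcal$. Choose $N$ so large that $(N-2)\nu/2>\beta$, and put
$$
L=t^{\beta/d},\qquad W_H=t^2\|A\e^{-tA}\1_H\|^2,\qquad\overline W_H=\theta(H)\min\{1,(t\lambda(H))^{2-N}\}.
$$
Then $L=o(\sqrt t)$. For $s\leq t$ we have $(s/t)^N(t\lambda)^2\e^{-2\lambda s}\leq C\min\{1,(t\lambda)^{2-N}\}$. Hence $W_H\leq C\overline W_H$, and
\begin{equation}\label{st1}
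t^\chi S(t)=a^2\sum_{H\colon r_H\leq\sqrt t}\Big(\frac{r_H}L\Big)^{4-2d}W_H,\qquad t^\chi R(t)\leq1+C\sum_H\Big(\frac{r_H}L\Big)^{4-2d}\overline W_H.
\end{equation}

\smallskip\noindent
{\it Step 1: tightness and truncation.} By \eqref{ev1}, $\Pr(\lambda(H)\leq\eps\,|\,\Fcal)\leq C|H|^C\eps^\beta$ for all $\eps>0$. Integrating this bound gives, for $y>0$ and $K\geq1$,
\begin{align}
\big\langle\min\{1,y\overline W_H\}\,\big|\,\Fcal\big\rangle&\leq C|H|^CL^{-d}\min\{y,y^{\nu/2}\},\label{st2}\\
\big\langle\overline W_H\1_{\{\lambda(H)>K/t\}}\,\big|\,\Fcal\big\rangle&\leq C|H|^CL^{-d}K^{\beta+2-N}.\label{st3}
\end{align}
Take $y=M^{-1}(r_H/L)^{4-2d}$ in \eqref{st2}, with $M\geq1$. Attach each hole to one of its sites closest to the origin, sum over the holes and take expectations. The result is at most $CM^{-\nu/2}$ times a Riemann sum of $\min\{|x|^{4-2d},|x|^{-d/2}\}$, which is integrable over $\R^d$. So $t^\chi R(t)$ is tight.

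The same computation applies to the holes violating
\begin{equation}\label{trunc}
\delta L\leq r_H\leq L/\delta,\qquad|H|\leq1/\delta.
\end{equation}
It shows that their contribution to \eqref{st1} tends to zero in probability, as first $t\to\infty$ and then $\delta\downarrow0$.

\smallskip\noindent
{\it Step 2: a single hole.} The {\it shape} $\sfr$ of $H$ consists of $H$ and the types of the bonds touching it, up to translation. For a hole of shape $\sfr$ let
$$
\Phi_{\sfr,t}(y)=t^\beta\big\langle1-\e^{-yW_H}\,\big|\,\Fcal\big\rangle,\qquad y>0.
$$
We claim that $\Phi_{\sfr,t}(y)$ has a limit $\Phi_\sfr(y)$ as $t\to\infty$. In this step, constants may depend on $\sfr$ and $y$.

Call $U\subset H$ {\it minimal} if it is a single site in case (V), or a pair of neighbours in case (C). For such $U$, let $\mathcal A_U$ be the event that the bonds of $\partial U$ have conductance at most $K/t$, and all other bonds touching $H$ have conductance in $[\eta,1/\eta]$. For fixed $K$ and $\eta$ and large $t$, these events are disjoint.

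If $\lambda(H)\leq cK/t$, then Lemma~\ref{lem:cut} provides a set $U$ whose boundary conductances are all at most $K/t$. By the discussion after that lemma, either $U$ is minimal and $\mathcal A_U$ occurs, or $q$ bonds have conductance at most $K/t$ and a further one has conductance outside $[\eta,1/\eta]$. By \eqref{st3}, the complement of $\bigcup_U\mathcal A_U$ therefore contributes at most
\begin{equation}\label{st4}
CK^{\beta+2-N}+CK^\beta\Pr\big(\om_{xy}\notin[\eta,1/\eta]\big)
\end{equation}
to $\Phi_{\sfr,t}(y)$.

On $\mathcal A_U$, write $\om_b=y_b/t$ for $b\in\partial U$. As $t\to\infty$, the matrix $A_H$ converges to the one in which the bonds of $\partial U$ are deleted, uniformly in $(y_b)\in[0,K]^q$ and in the other conductances. Since $\Z^d\setminus U$ is connected, the limit has the simple eigenvalue $0$ with eigenvector $\1_U$, and its other eigenvalues are bounded away from zero. Let $\theta_0=\lim\theta(U)$, which is $1$ in case (V) and twice the inner conductance in case (C). The normalised principal eigenfunction $\varphi$ converges to $\theta_0^{-1/2}\1_U$. The identity
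$$
\lambda(H)(\varphi,\1_U)=\sum_{x\in U,\,x'\notin U}\om_{xx'}\big(\varphi(x)-\varphi(x')\big)
$$
then shows that $t\lambda(H)\to\lambda_0=\sum_by_b/\theta_0$. Hence $W_H\to\theta_0\lambda_0^2\e^{-2\lambda_0}$, again uniformly.

If $\partial U$ contains a strong bond, then $\mathcal A_U$ is empty for large $t$. Otherwise, $t^\beta$ times the conditional law of $(y_b)$ converges weakly on $[0,K]^q$ to a positive multiple of $\prod_by_b^{\gamma-1}\d y_b$. So the contribution of each $\mathcal A_U$ to $\Phi_{\sfr,t}(y)$ converges. Letting $\eta\downarrow0$ and then $K\to\infty$ in \eqref{st4} proves the claim.

By concavity in $y$, the convergence is locally uniform on $(0,\infty)$. The limit is strictly positive for the shape of a cell.

\smallskip\noindent
{\it Step 3: the Laplace transform.} Let $S_\delta(t)$ be the part of $S(t)$ coming from the holes that satisfy \eqref{trunc}. By conditional independence, for $s>0$ and large $t$,
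$$
\big\langle\e^{-st^\chi S_\delta(t)}\,\big|\,\Fcal\big\rangle=\prod_{H\text{ as in }\eqref{trunc}}\Big(1-L^{-d}\,\Phi_{\sfr(H),t}\big(sa^2(r_H/L)^{4-2d}\big)\Big).
$$
Only finitely many shapes occur here. Let $\iota_\sfr$ be the density of the holes of shape $\sfr$, and $|\sfr|$ their number of sites. By Step~2 and the ergodic theorem, the product converges almost surely to
$$
\exp\Big\{-\sum_{|\sfr|\leq1/\delta}\iota_\sfr\int_{\delta\leq|x|\leq1/\delta}\Phi_\sfr\big(sa^2|x|^{4-2d}\big)\,\d x\Big\}.
$$
As $\delta\downarrow0$, the sum converges to $cs^\nu$, by the substitution $x\mapsto s^{1/(2d-4)}x$. The constant $c$ is finite by \eqref{st2} and (K2). It is positive because the cells have a positive density.

By Step~1, $t^\chi S(t)$ thus converges in distribution to a one-sided stable law of index $\nu$. Since $\chi<d/2$ and $t^\chi R(t)$ is tight, \eqref{exp2} shows that $t^\chi p_{2t}(0,0)$ has the same limit. This proves Theorem~\ref{thm:poly}(ii).\qed

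\begin{proof}[Proof of Corollary~\ref{cor:bridge}]
Take $z=x$ in Section~\ref{sec:proof1}. By the Markov property and reversibility, the conditional probability equals
$$
\frac{(u_\tau,\e^{-2(t-\tau)A}u_\tau)}{p_{2t}(x,x)}=\frac{\|\psi_t\|^2}{p_{2t}(x,x)}=\frac{S(t)+o(R(t))}{k_{2t}(0)+S(t)+o(R(t))},
$$
where we used \eqref{psiv} and \eqref{exp2}. If \eqref{LLT} holds, then $S(t)=o(t^{-d/2})$ and $R(t)=O(t^{-d/2})$ by Section~\ref{sec:as}, so the ratio tends to zero. In the situation of Theorem~\ref{thm:poly}(ii), $t^\chi R(t)$ is tight, $t^\chi k_{2t}(0)\to0$, and $t^\chi S(t)$ has a strictly positive limit in distribution. So the ratio tends to one in probability.
\end{proof}

\end{document}
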